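\documentclass[a4paper]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}
\newtheorem*{convention}{Convention}

\newcommand{\dn}[1]{{\downarrow_{#1}}}
\newcommand{\up}[1]{{\uparrow_{#1}}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Inf}{\mathrm{I}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\df}[1]{\emph{\bfseries #1}}

\begin{document}
\title{\bf Plays, Pointers and Real Time:\\ Kolmogorov Machines Are Slower than\\ Sch\"onhage Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}
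\maketitle

\begin{abstract}
A strategy in game semantics computes by appending moves to a play and following pointers back into it. A Kolmogorov--Uspensky machine computes by rewriting a graph of bounded degree. We show that neither can keep pace with a machine that overwrites shared memory. We give a problem on words over a finite alphabet that a Sch\"onhage storage modification machine solves in real time, and prove that no pointer machine of \emph{bounded influence} does so. This class contains Kolmogorov--Uspensky machines, pure Lisp, lazy evaluation and Yamada's viable strategies. In particular, Sch\"onhage's question of 1980, whether Kolmogorov--Uspensky machines simulate his machines in real time, has a negative answer. The proof makes no assumption on how the data are encoded. For indivisible data, we also prove an optimal $\Omega(N\log N)$ bound on total time for the same class, which extends Pippenger's separation of pure from impure Lisp to lazy evaluation.
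\end{abstract}

\section{Introduction}
This paper compares the step counts of several models of computation in which every step is local. Its main result is an unconditional lower bound, which separates models that have long been known to compute the same functions.

\begin{convention}
All machines are deterministic and \df{online}: they answer each input symbol before reading the next.
\end{convention}

\subsection{Search for a measure of computational steps}
Yamada \cite{Yam17} proposed games and strategies as a foundation of computation, alongside Turing machines, Gandy's machines and Gurevich's abstract state machines. His \emph{viable} strategies find their next move from a few earlier ones, reached along justification pointers, by means of finite tables. He proved them Turing complete, and later studied the automata that suffice to run them \cite{Yam18}. He also suggested that counting their moves might give an accurate measure of complexity, and asked how the approach extends to strategies with state.

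Turing completeness does not tell us whether this measure agrees with others. A play only grows, so a move that has been made cannot be changed. To judge the measure, we have to know whether this restriction costs time.

\subsection{Our research problem: overwriting shared memory}
The question is older than game semantics. Kolmogorov and Uspensky \cite{KU58} modelled an algorithm as the local rewriting of an undirected graph of bounded degree. Sch\"onhage \cite{Sch80} allowed directed graphs in which only the out-degree is bounded, so that any number of cells may point to one cell. His \emph{storage modification machines} are real-time equivalent to random access machines with successor, and correspond to abstract state machines with unary functions \cite{DDG97}. They simulate Kolmogorov--Uspensky machines in real time, that is, with a constant-factor slowdown between any two input or output events. The converse was left open \cite{Sch80,Gur88}:
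\begin{quote}
Can every Sch\"onhage machine be simulated in real time by a Kolmogorov--Uspensky machine?
\end{quote}
The same question arises for plays and for functional programs, which may share a cell freely but may not keep overwriting it. We answer all these questions with one theorem.

\subsection{A tape with bookmarks}\label{SecProblem}
Consider a one-way infinite tape of bits, initially zero, with a head. Consider also a \emph{current name}, which is a binary word, initially empty. The input of the \df{bookmark problem} is a sequence of the following commands:
\begin{itemize}
\item $\mathsf{rewind}$ and $\mathsf{right}$ move the head to position $0$, or one position to the right;
\item $\mathsf{write}_0$ and $\mathsf{write}_1$ set the bit under the head;
\item $\mathsf{clear}$ empties the current name, and $\mathsf{append}_0$ and $\mathsf{append}_1$ extend it by a bit;
\item $\mathsf{mark}$ attaches the current name to the position of the head;
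\item $\mathsf{read}$ asks for the bit now at the position to which the current name is attached.
\end{itemize}
Every other command is answered by $0$, and so is $\mathsf{read}$ on an unattached name.

A Sch\"onhage machine keeps the tape as a list and the names in a binary tree, with a pointer from each attached name to its tape cell. Each command then takes constant time. A single $\mathsf{write}$ changes what is seen through all the bookmarks of a cell at once. We show that this effect cannot be imitated.

\subsection{Towards a lower bound}
We store many lists of bookmarks, write a fresh word $x$ on the tape, and read $x$ through one of the lists. Let Alice know the lists and let Bob know $x$. If they are to find the bits selected by a list, then either Alice must say much about the list or Bob must give away a sizeable part of $x$. We turn a fast machine into a conversation in which neither happens.

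There are two difficulties. First, while writing $x$ the machine may consult the stored lists, and encode $x$ in a way that depends on them. We therefore look at windows of the past of very different lengths, and choose one near whose cells the writing of $x$ seldom passes. Second, a pointer is followed in one step but takes many bits to communicate. We therefore group the visited cells into clusters of radius $r$ and communicate one address for each cluster. This is affordable when the cells within $r$ pointers of an overwritten cell number only $2^{O(r)}$ on average. We call this property \emph{bounded influence}.

\subsection{Our contribution and related work}
We prove that no machine of bounded influence solves the bookmark problem in real time (Theorem~\ref{ThmMain}). This settles the question above and its counterparts for functional programs and viable strategies (Corollaries~\ref{CorKU} and~\ref{CorOthers}). If the tape holds indivisible atoms instead of bits, we prove that $N$ commands take $\Omega(N\log N)$ steps in total (Theorem~\ref{ThmAtoms}). The first theorem concerns the delay of the answers; we do not prove a superlinear bound on total time for bits.

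Grigoriev \cite{Gri76} separated Kolmogorov--Uspensky machines from Turing machines in real time. Variants of pointer machines and pointer algorithms are compared in \cite{Shv91,BA95,CR06}. We know of no earlier separation of Sch\"onhage machines from Kolmogorov--Uspensky machines for problems whose input and output are plain words.

The closest earlier theorem is Pippenger's \cite{Pip97}. He showed that pure, eager Lisp loses a logarithmic factor against Lisp with mutation, for an online problem about indivisible atoms. Bird, Jones and de Moor \cite{BJM97} then solved his problem in linear time by lazy evaluation, which left open whether laziness can always replace mutation. Theorem~\ref{ThmAtoms} shows that it cannot. Theorem~\ref{ThmMain} dispenses with atoms, for real-time computation.

Several ingredients come from lower bounds for data structures. Windows of increasing length are the epochs of Fredman and Saks \cite{FS89}. Lemma~\ref{LemIndex} is an entropy version of the asymmetric communication bounds of \cite{MNSW98}. Our input follows the pattern of P\u{a}tra\c{s}cu's multiphase problem \cite{Pat10}. Communication between time intervals, helped by a prover, appears in \cite{PT11}, and keeping track of the correlation between the players' inputs is central to \cite{KW20}. What we add is the notion of bounded influence and the two conversations of Sections~\ref{SecUpdate} and~\ref{SecQuery}.

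\subsection{The structure of the paper}
Section~\ref{SecPrelim} defines the machines and collects two facts about entropy. Section~\ref{SecLower} proves the lower bounds, and Section~\ref{SecConcl} lists what remains open.

\begin{notation}
Logarithms are to base $2$. We write $\Ent$ for Shannon entropy and $\Inf$ for mutual information. All random variables take finitely many values.
\end{notation}

\section{Preliminary: pointer machines and conversations}\label{SecPrelim}
\subsection{Pointer machines}
\begin{definition}[Pointer machines]
A \df{heap} is a finite set of \df{cells}. The \df{contents} of a cell are a label from a fixed finite set and $d$ pointers to cells. A \df{pointer machine} has a finite control and $\nu$ registers, each holding a cell, and starts with a single cell. In one step it may do one of the following:
\begin{itemize}
\item copy a register, or load a pointer of a held cell into a register;
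\item branch on the label of a held cell, or on the equality of two registers;
\item \df{overwrite} the label of a held cell, or one of its pointers by a held cell;
\item create and hold a new cell, each of whose pointers leads to a held cell or to itself;
\item read an input symbol, or write an output symbol.
\end{itemize}
It works in \df{real time} if it spends at most $C$ steps on each input symbol, for some constant $C$.
\end{definition}

Up to constant factors these are Sch\"onhage's machines. We number the cells in order of creation and call the numbers \df{addresses}. The program has no access to them.

\begin{notation}
For a set $U$ of cells of a heap, $\dn{\rho}U$ is the set of cells reachable from $U$ along at most $\rho$ pointers. Similarly, $\up{\rho}U$ is the set of cells from which $U$ is so reachable. We call $\dn{\rho}a$ the \df{$\rho$-ball} of the cell $a$. It has at most $(d+1)^\rho$ elements.
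\end{notation}

\begin{lemma}[Discovery forests]\label{LemForest}
Consider $q$ consecutive steps starting from a heap $\M$. Let $A$ be the set of cells of $\M$ that are held at some time during them. Then $|A|\le q+\nu$, and $A$ carries a forest whose roots are the cells held initially, whose edges are pointers of $\M$, and in which each cell is first held after its parent. Every overwritten cell of $\M$ is in $A$, and every pointer written leads into $A$ or to a new cell.
\end{lemma}
\begin{proof}
The size bound and the last sentence are immediate from the instructions. A cell $a\in A$ that is not held initially is first obtained by loading a pointer. That pointer was not written during these steps, since otherwise $a$ would have been held earlier. So it is a pointer of $\M$, and its source is the parent of $a$.
\end{proof}

\begin{definition}[Cutting a forest]\label{DefCut}
To \df{cut} such a forest at scale $\rho\ge1$, choose a residue modulo $\rho$ that occurs least often among the depths of its cells. The roots and the cells whose depth has this residue are the \df{tops}. The \df{cluster} of a top consists of the cells for which it is the nearest top at or above them.
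\end{definition}

There are at most $|A|/\rho+\nu$ tops, and each cell lies fewer than $\rho$ edges below the top of its cluster.

\subsection{Bounded influence}
\begin{definition}[Bounded influence]
A step \df{disturbs} a cell $a$ \df{at radius $\rho$} if it overwrites a cell of the current $\rho$-ball of $a$. A machine has \df{bounded influence} if there is an integer $\Lambda\ge d+1$ with the following property. For all $\rho$ and $N$, the first $N$ steps of any run give at most $\Lambda^{\rho+1}N$ pairs of a step and a cell that it disturbs at radius $\rho$.
\end{definition}

\begin{lemma}[Stability]\label{LemStable}
Suppose that a cell exists at the start of a sequence of steps and is not disturbed at radius $\rho$ during it. Then no cell of its initial $\rho$-ball is overwritten, and its $\rho$-ball stays the same throughout.
\end{lemma}
\begin{proof}
The ball does not change until one of its cells is overwritten, and the first step that does so disturbs the cell.
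\end{proof}

\begin{lemma}[Sufficient conditions]\label{LemClasses}
A machine has bounded influence if its heaps have bounded in-degree, or if it overwrites each cell a bounded number of times.
\end{lemma}
\begin{proof}
If in-degrees are at most $\Delta$, a step disturbs at most $(\Delta+1)^\rho$ cells at radius $\rho$. If each cell is overwritten at most $w$ times, then it points to at most $d+w$ cells in the course of a run. So at most $(1+d+w)^\rho$ cells ever belong to the $\rho$-ball of a given cell, which is therefore disturbed at most $w(1+d+w)^\rho$ times. After $N$ steps there are at most $N+1$ cells.
\end{proof}

\begin{example}[Kolmogorov--Uspensky machines]\label{ExKU}
Such a machine keeps a finitely labelled undirected graph of bounded degree, and rewrites a bounded neighbourhood of an active vertex at each step. Represent an edge by two pointers and an absent edge by a pointer from a cell to itself. This gives a pointer machine of bounded in-degree, with a constant-factor slowdown.
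\end{example}

\begin{example}[Functional programs]\label{ExFun}
A pure Lisp program overwrites nothing, even if it may compare pointers. Consider next a fixed lazy program over algebraic data types, run on a call-by-need machine such as Sestoft's \cite{Ses97}. Its closures and stack frames are cells. The only overwriting is the marking and updating of a suspended computation, which happens once for each suspension. In both cases sharing is unrestricted.
\end{example}

\begin{example}[Viable strategies]\label{ExPlay}
Store each move of a play as a cell that points to its predecessor, its justifier and the opening move of its view. At Player's turn, the last three moves of the view are the last move, its justifier, and the predecessor of that justifier. These are the moves passed to an instruction strategy in \cite{Yam17}. The finite state used there is computed from the state at the predecessor or the justifier, and is kept in the label.

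The unbounded tags of moves are words, which we store as lists. An instruction strategy reads and produces them letter by letter. It consults a bounded window of its own play and the depths of brackets, which we keep on stacks. Suppose that the environment's moves come from a finite set and are initial or justified by the preceding move. Then a viable strategy is run by a machine that never overwrites, in a constant number of steps per move. Here internal moves and moves of instruction games are counted.
\end{example}

\subsection{Conversations}
\begin{definition}[Conversations]
Let Alice hold a random variable $G$, and let Bob hold an independent random variable $x$. A \df{conversation} is a finite sequence of random variables, each of which is one of the following:
\begin{itemize}
\item a \df{message} of Alice, which is a function of $G$ and the earlier items;
\item a message of Bob, which is a function of $x$ and the earlier items;
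\item a \df{coin}, which is independent of $G$, $x$ and the earlier items;
\item a \df{hint}, which is arbitrary.
\end{itemize}
\end{definition}
Conversations of varying length are padded with empty messages.

\begin{lemma}[Correlation]\label{LemCorr}
For a conversation $\Pi$, the quantity $\Inf(G;x\mid\Pi)$ is at most the sum of the entropies of the hints.
\end{lemma}
\begin{proof}
Initially $\Inf(G;x)=0$. Let $\Pi'$ be the items so far and $Y$ the next. Then
\[
\Inf(G;x\mid\Pi',Y)\le\Inf(G,Y;x\mid\Pi')=\Inf(G;x\mid\Pi')+\Inf(Y;x\mid G,\Pi').
\]
The last term vanishes for a coin or a message of Alice, and is at most $\Ent(Y)$ for a hint. Messages of Bob are symmetric.
\end{proof}

\begin{definition}[Patterns]
Let $n=b\ell$, and divide the positions $0,\dots,n-1$ into $\ell$ blocks of length $b$. A \df{pattern} $\pi$ selects a position $\pi(h)$ in the $h$-th block, for $h=1,\dots,\ell$. For $x\in\{0,1\}^n$ we write $x|\pi$ for the word $x_{\pi(1)}\cdots x_{\pi(\ell)}$.
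\end{definition}

\begin{lemma}[Indexing]\label{LemIndex}
Let $x\in\{0,1\}^n$, a pattern $\pi$, and $\Pi$ be jointly distributed, with $x|\pi$ a function of $\Pi$. Suppose that $\Ent(\pi\mid x,\Pi)\ge\ell(\log b-c)$, where $c\geq 0$. Then for each integer $q$ with $1\le q\le 2^{-2(c+1)}b$,
\[
q\ell/2\ \le\ n-\Ent(x\mid\Pi)+q\,\Inf(x;\pi\mid\Pi).
\]
\end{lemma}
\begin{proof}
Given $(x,\Pi)$, draw $\pi^1,\dots,\pi^q$ independently from the conditional distribution of $\pi$. Let $U$ be the set of positions that they select. Each $x|\pi^i$ is determined by $\Pi$, so
\[
\Ent(x\mid\Pi,\pi^1,\dots,\pi^q)\le n-\Ex|U|.
\]
Conditional independence gives $\Inf(x;\pi^1,\dots,\pi^q\mid\Pi)\le q\,\Inf(x;\pi\mid\Pi)$. It therefore suffices to show that $\Ex|U|\ge q\ell/2$.

Fix $i$, and let $p_h$ be the probability that $\pi^i(h)$ is one of $\pi^1(h),\dots,\pi^{i-1}(h)$. Then
\[
\Ent(\pi^i(h)\mid\pi^1,\dots,\pi^{i-1})\le 1+p_h\log q+(1-p_h)\log b\le 1+\log b-2(c+1)p_h.
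\]
The sum of the left-hand sides over $h$ is at least $\Ent(\pi^i\mid x,\Pi,\pi^1,\dots,\pi^{i-1})$, which equals $\Ent(\pi\mid x,\Pi)$. Hence $\sum_hp_h\le\ell/2$. So each $\pi^i$ contributes at least $\ell/2$ new positions in expectation.
\end{proof}

\section{Lower bounds}\label{SecLower}
Until Theorem~\ref{ThmMain}, we assume for a contradiction that a machine of bounded influence, with constant $\Lambda\ge 2$, solves the bookmark problem in at most $C$ steps per command.

\subsection{The hard input}\label{SecInput}
Put
\[
c=250\,C\log\Lambda,\qquad \gamma=2^{-2(c+1)},
\]
and fix an integer $k$ so large that
\[
\varepsilon:=\frac{54\,C\log\Lambda}{k}<\frac{\gamma}{4}.
\]
Let $s$ be an integer tending to infinity. For $m=1,\dots,k$, put
\[
b=s,\quad \ell=s^3,\quad n=s^4,\qquad r_m=20^ms^2,\quad R_m=\Lambda^{r_m},\quad K_m=R_m^{10}.
\]

\begin{convention}
Asymptotic notation refers to $s\to\infty$, with constants that may depend on the machine and on $k$. Inequalities are asserted for large $s$. In particular, every polynomial in $s$ is less than $R_1$.
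\end{convention}

The input consists of \df{rounds} $i=1,\dots,2K_k$. Write $\langle i\rangle$ for $i$ in binary, padded to a common length $O(s^2)$. Round $i$ has two parts.
\begin{enumerate}
\item It stores a pattern $\pi_i$, by attaching the name $\langle i\rangle0^h$ to the position $\pi_i(h)$ for $h=1,\dots,\ell$.
\item It performs an \df{update}: it rewinds the tape and writes a word of length $n$, in $2n+1$ commands.
\end{enumerate}
All patterns and words are uniform and independent. A round has polynomially many commands in $s$, so every address has $O(s^2)$ bits.

The \df{query} for $j$ spells the name $\langle j\rangle$ and then repeats $\mathsf{append}_0,\mathsf{read}$ exactly $\ell$ times. It has at most $3\ell$ commands. If the tape holds $x$, its answers reveal $x|\pi_j$.

\begin{lemma}[A typical round]\label{LemTypical}
There is $T$ with $K_k<T\le2K_k$ such that, with probability $1-o(1)$, the following hold for all $m$:
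\begin{enumerate}
\item[(a)] at most $R_m^{14}$ cells are disturbed at radius $3r_m$ during rounds $T-K_m+1,\dots,T$;
\item[(b)] at most $R_m^2$ cells are disturbed at radius $r_m$ during round $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
The whole input takes $K_k\,s^{O(1)}$ steps. Choose $T$ uniformly. By bounded influence, the expected number in (a) is at most $K_mR_m^3s^{O(1)}=R_m^{13}s^{O(1)}$, and that in (b) is at most $R_ms^{O(1)}$. Apply Markov's inequality and fix a best $T$.
\end{proof}

We stop the input after round $T$, and call it \df{good} if (a) and (b) hold for all $m$. From now on, \emph{the} update is that of round $T$.

\begin{notation}
Let $x$ be the word written by the update, and $G$ the whole input before it. These are the variables of Bob and Alice. Let $\M$ and $\M'$ be the heaps before and after the update. Let $A$ be the set of cells of $\M$ held during the update, and $W\subseteq A$ the set of those overwritten. Thus $|A|\le3Cn$. Arrows $\up{}$ and $\dn{}$ refer to $\M$ unless we say otherwise.
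\end{notation}

\subsection{Choosing a window}
The \df{$m$-th window} runs from the beginning of round $T-K_m+1$ to the beginning of the update. Let $D_m$ be the set of cells created or overwritten in it. The window has at most $R_m^{11}$ steps, so $|D_m|\le R_m^{11}$.

\begin{definition}[Zones]
A cell $a$ of $\M$ is \df{$m$-light} if $|\up{r_m}a|\le R_m^2$. Put
\[
B_m(a)=\begin{cases}\dn{2r_m}\up{r_m}a&\text{if $a$ is $m$-light,}\\ \dn{2r_m}a&\text{otherwise.}\end{cases}
\]
Call $a$ \df{$m$-exposed} if $B_m(a)$ meets $D_m$. The \df{zone} $Z_m$ is $\up{r_m}$ of the set of $m$-exposed cells.
\end{definition}

These notions depend on $G$ alone. We always have $a\in B_m(a)$ and $|B_m(a)|\le R_m^4$.

\begin{lemma}[Zones are small]\label{LemZones}
On a good input, every cell of $W$ is $m$-light, and $|Z_m|\le R_m^{18}$.
\end{lemma}
\begin{proof}
Omit the subscript $m$. By Lemma~\ref{LemStable}, each cell of $\up{r}W$ is disturbed at radius $r$ during the update. So (b) gives the first claim.

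By the same lemma, each cell of $\up{3r}D$ was created in the window or disturbed at radius $3r$ in it. Hence $|\up{3r}D|\le2R^{14}$ by (a). If an exposed cell $a$ is not light, then $a\in\up{2r}D$, and so $\up{r}a\subseteq\up{3r}D$. The light exposed cells lie in $\dn{r}\up{2r}D$. There are at most $2R^{15}$ of them, and each contributes at most $R^2$ cells to $Z$. In total, $|Z|\le 2R^{14}+2R^{17}\le R^{18}$.
\end{proof}

Write $Z_{<m}=Z_1\cup\dots\cup Z_{m-1}$. The $k$ sets $Z_m\setminus Z_{<m}$ are disjoint, so we can fix $m$ with
\begin{equation}\label{EqAnnulus}
\Ex\,|A\cap(Z_m\setminus Z_{<m})|\le 3Cn/k.
\end{equation}

\begin{convention}
We now write $r,R,K,D,B$ for $r_m,R_m,K_m,D_m,B_m$. The words \emph{window}, \emph{light} and \emph{exposed} refer to this $m$. Let $P$ be the input before the window, and $\M_0$ the heap at its beginning.
\end{convention}

Since $R_{m-1}^{18}=R^{9/10}$, on a good input we have
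\begin{equation}\label{EqInner}
|Z_{<m}|+\nu\le R.
\end{equation}

\subsection{A conversation about the update}\label{SecUpdate}
Our first conversation lets Bob learn the part of the heap around the update, while revealing little about $x$.

\begin{lemma}[Update conversation]\label{LemUpdate}
There is a conversation $(P,\Pi_1)$, whose first hint says whether the input is good, with the following properties.
\begin{enumerate}
\item Its hints have total entropy $o(\ell)$.
\item $\Ent(\Pi_1\mid G)\le\varepsilon n+o(n)$.
\item $\Ent(\Pi_1\mid x,P)\le K$.
\item If the input is not good, then $\Pi_1$ contains $x$. If it is good, then $(x,P,\Pi_1)$ determines the run of the machine during the update, a table of contents that is correct for $\M$ on $\dn{2r}(A\cup\up{r}W)$, and a set of at most $R^{15}$ addresses that contains $\up{r}W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Alice sends $P$, from which Bob computes $\M_0$. If the hint says that the input is not good, Bob sends $x$ and the conversation ends. Suppose that it is good.

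\emph{Anchors.} Let $V$ be the set of cells held at the beginning of the update, and put $F=\dn{r}(V\cup Z_{<m})$. Consider an exposed $a\in A\setminus F$. Its depth in the discovery forest of the update exceeds $r$, so $a$ and its $r-1$ nearest ancestors form a path of $r$ cells. This path lies in $Z_m$ because $a$ is exposed. It avoids $Z_{<m}$ because $a\notin F$.

By a fixed rule, choose a maximal family of pairwise disjoint paths of this form. Call the highest cell of each an \emph{anchor}. The anchors lie in $Z_m$, and their number is at most
\begin{equation}\label{EqAnchors}
|A\cap(Z_m\setminus Z_{<m})|/r.
\end{equation}
By maximality, every exposed $a\in A\setminus F$ lies at most $2r$ edges below an anchor in the forest. The second hint lists the steps of the update at which the anchors are first held. It has $O((n/r)\log s)=o(\ell)$ bits, which proves (1).

\emph{Messages.} To \emph{disclose} a cell $a$, Alice sends the addresses and the contents in $\M$ of all cells in $B(a)\cap D$. She begins by sending the control state, the registers and the number of cells of $\M$, and by disclosing every cell of $F$. Bob then simulates the update. He takes the contents of a cell of $\M$ from what he has received if it is there, and from $\M_0$ otherwise. At each hinted step he sends the address of the anchor $u$ just obtained, and Alice discloses every cell of $\dn{2r}u$.

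Every exposed $a\in A$ is thus disclosed before its contents are needed. For every other $a\in A$, the set $B(a)\cap D$ is empty. Cells outside $D$ have the same contents in $\M_0$ and $\M$. By induction on the steps, Bob's simulation is correct, and in the end his table is correct on $B(a)$ for every $a\in A$. Since the cells of $W$ are light, these sets cover $\dn{2r}(A\cup\up{r}W)$.

\emph{Candidate addresses.} Let $E\subseteq D$ be the set of cells received. Consider the set consisting of $E$ and the cells of $\M_0$ whose $r$-ball \emph{in $\M_0$} meets $E\cup W$. Bob can compute it.

This set contains $\up{r}W$. Indeed, take a path of length at most $r$ in $\M$ from a cell $u$ to $W$, and its first cell $z$ in $D\cup W$. Then $z\in\up{r}W$, so $z$ has been received if it is in $D$. Thus $z\in E\cup W$. Either $u=z$, or the path from $u$ to $z$ already exists in $\M_0$. If $u=z\notin E$, then $u\in W\setminus D$ is a cell of $\M_0$. In every case $u$ is in the set.

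By Lemma~\ref{LemStable}, each member of the set outside $E$ is disturbed at radius $r$ in the window or the update. So the set has at most $R^{11}+R^{14}\le R^{15}$ members, by (a). This proves (4).

\emph{Costs.} Given $G$, the conversation is determined by the hints and Bob's messages. Bad inputs contribute $o(n)$ to their entropy. On a good input each anchor lies in the set $Z_m$, which $G$ determines, and so costs at most $18r\log\Lambda$ bits by Lemma~\ref{LemZones}. By \eqref{EqAnnulus} and \eqref{EqAnchors}, the expected total is at most $54Cn(\log\Lambda)/k=\varepsilon n$. This proves (2).

Given $x$ and $P$, the conversation is determined by the hints and Alice's messages. By \eqref{EqInner}, $|F|\le R^2$. There are fewer than $R$ anchors, so she discloses at most $2R^3$ cells. Each disclosure lists at most $R^4$ cells, of $O(s^2)$ bits each. The hints and her messages therefore take fewer than $R^{9}$ bits, which proves (3).
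\end{proof}

\subsection{A conversation about the query}\label{SecQuery}
Let the coin $j$ be uniform on $\{T-K+1,\dots,T\}$. After the update we give the machine the query for $j$. In the second conversation Alice simulates this query while revealing only $c$ bits for each entry of the pattern. It is essential that $c$ does not depend on $k$.

\begin{lemma}[Query conversation]\label{LemQuery}
There is a conversation $\Pi=(P,\Pi_1,j,\Pi_2)$, ending with $x|\pi_j$, with the following properties.
\begin{enumerate}
\item The hints in $\Pi_2$ have total entropy $o(\ell)$.
\item $\Ent(\Pi_2\mid G,\Pi_1,j)=o(n)$.
\item $\Ent(\Pi_2\mid x,P,\Pi_1,j)\le(c-1)\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
If the input is not good, Alice knows $x$ and sends $x|\pi_j$. Suppose that it is good.

\emph{Clusters.} Let $Q$ be the set of cells of $\M'$ held during the query, so that $|Q|\le4C\ell$. Put
\[
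t=\Bigl\lfloor\frac{\log s}{2\log\Lambda}\Bigr\rfloor,\qquad\text{so that}\quad \Lambda^t\le\sqrt s\quad\text{and}\quad \frac{\log s}{3\log\Lambda}\le t\le r.
\]
Cut the discovery forest of the query at scale $r$, obtaining \emph{major} tops, and at scale $t$, obtaining \emph{minor} tops. Clusters will always be those of the major tops. Call a major top and its cluster \emph{stale} if the top was created during the update or lies in $\up{r}W$, and \emph{clean} otherwise. We use two facts.
\begin{enumerate}
\item[(i)] The cells of the $r$-ball of a clean top have the same contents in $\M$ and $\M'$. So Alice can explore its cluster by herself once she has its address.
\item[(ii)] Bob knows the contents in $\M'$ of all cells in the $2r$-ball, taken in $\M'$, of a stale top.
\end{enumerate}
Fact (i) is immediate. For (ii), consider a path of length at most $2r$ in $\M'$ from the top. If the top is in $\up{r}W$ and the path uses only pointers of $\M$, it stays in $\dn{2r}\up{r}W$. Otherwise, by Lemma~\ref{LemForest}, it ends in a new cell, or its part after the last pointer written by the update starts in $A$ and stays in $\dn{2r}A$. Now apply Lemma~\ref{LemUpdate}(4).

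\emph{Short names.} The $t$-balls in $\M'$ of the cells of $Q$ contain at most $4C\ell\sqrt s\le s^4$ cells in all. The product of the positive differences of their addresses is less than $2^{s^{11}}$. Since $\operatorname{lcm}(1,\dots,N)\ge2^N$ for $N\ge7$ \cite{Nai82}, some positive integer $p\le s^{11}$ does not divide this product. These addresses are then distinct modulo $p$. We call the residues \emph{short names}. Each has at most $12\log s$ bits.

The hints are the least such $p$, the two residues used for cutting, and one bit for each major top, in order of discovery, saying whether it is stale. They take $O(\log s+\ell/r)=o(\ell)$ bits. This proves (1).

\emph{Messages.} Bob sends the control state and the addresses in the registers after the update. Alice then simulates the query. She identifies cells of $\M'$ by their short names, and keeps a private record of what the query creates and overwrites. When a cell $z$ of $\M'$ is first held, she knows its parent and depth. So she knows whether it is a top, and whether its cluster is stale. She asks a question in two cases.
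\begin{itemize}
\item If $z$ is a major or minor top in a stale cluster, she asks Bob to \emph{describe} it. He sends the short names and contents of the cells at distance less than $t$ from $z$ in $\M'$, giving pointers by short names. He can do so by (ii). She refers to $z$ by its short name, with one exception: if $z$ is a major top whose parent is in a clean cluster, she sends its address.
\item If $z$ is a clean major top whose parent is in a stale cluster, she sends its short name and Bob returns its address.
\end{itemize}
Whenever she sends a short name, the cell is a root or has occurred in an earlier description, so Bob knows its address. Conversely, she has the address of every clean top: it is a root, or Bob has returned its address, or she has found it in a clean cluster. She therefore knows the contents of every cell in a clean cluster, by (i). A cell in a stale cluster lies fewer than $t$ edges below a major or minor top of the same cluster, so it has been described by the time its contents are needed. The simulation is thus correct, and she finishes by sending $x|\pi_j$.

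\emph{Costs.} Alice asks at most one question for each top, hence at most $5C\ell/t$ questions. Each description has $O(\sqrt s\log s)$ bits. Bob also sends $O(\ell/r)$ addresses, of $O(s^2)$ bits each. His messages total $O(\ell\sqrt s)=o(n)$ bits, which proves (2).

When Alice sends an address, it is that of a stale top which is a cell of $\M$, and so it lies in $\up{r}W$. Given $(x,P,\Pi_1)$, it can be encoded in $15r\log\Lambda+1$ bits, by Lemma~\ref{LemUpdate}(4). Allow two more bits for the kind of each message. Her messages can then be encoded in at most
\[
\frac{5C\ell}{t}\,(12\log s+2)+\Bigl(\frac{4C\ell}{r}+\nu\Bigr)(15r\log\Lambda+1)+\ell+2
\ \le\ \bigl(241\,C\log\Lambda+o(1)\bigr)\ell
\]
bits. Together with the hints, this proves (3).
\end{proof}

\subsection{The real-time separation}
\begin{theorem}[Main theorem]\label{ThmMain}
The bookmark problem is solved in real time by a pointer machine, but by no pointer machine of bounded influence.
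\end{theorem}
\begin{proof}
The first claim was shown in Section~\ref{SecProblem}. For the second, we apply Lemma~\ref{LemIndex} to the conversation $\Pi$ of Lemma~\ref{LemQuery}, with $\pi=\pi_j$.

The $K$ patterns of the window are uniform and independent given $x$ and $P$. By subadditivity and Lemma~\ref{LemUpdate}(3),
\[
\Ent(\pi_j\mid x,P,\Pi_1,j)\ge\frac{K\ell\log b-\Ent(\Pi_1\mid x,P)}{K}\ge\ell\log b-1.
\]
Lemma~\ref{LemQuery}(3) then gives $\Ent(\pi_j\mid x,\Pi)\ge\ell(\log b-c)$.

Next, $x$ is uniform given $G$ and $j$, and $P$ is a function of $G$. By Lemmas~\ref{LemUpdate}(2) and~\ref{LemQuery}(2),
\[
\Ent(x\mid\Pi)\ge\Ent(x\mid G,\Pi)\ge n-\Ent(\Pi_1,\Pi_2\mid G,j)\ge n-\varepsilon n-o(n).
\]
Finally, $\pi_j$ is a function of $G$ and $\Pi$. By Lemma~\ref{LemCorr},
\[
\Inf(x;\pi_j\mid\Pi)\le\Inf(x;G\mid\Pi)=o(\ell).
\]
Take $q=\lfloor\gamma b\rfloor$ in Lemma~\ref{LemIndex}. Since $b\ell=n$, we obtain $\gamma n/2\le\varepsilon n+o(n)$. This contradicts $\varepsilon<\gamma/4$.
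\end{proof}

\begin{corollary}[Sch\"onhage's question]\label{CorKU}
Some Sch\"onhage machine is not simulated in real time by any Kolmogorov--Uspensky machine.
\end{corollary}
\begin{proof}
A real-time simulation of the machine of Section~\ref{SecProblem} would solve the bookmark problem in real time. This is impossible by Example~\ref{ExKU}, Lemma~\ref{LemClasses} and Theorem~\ref{ThmMain}.
\end{proof}

\begin{corollary}[Programs and strategies]\label{CorOthers}
No pure Lisp program and no lazy functional program solves the bookmark problem in real time. No viable strategy solves it with a bounded number of moves per command, if internal moves and moves of instruction games are counted.
\end{corollary}
\begin{proof}
Combine Examples~\ref{ExFun} and~\ref{ExPlay} with Lemma~\ref{LemClasses} and Theorem~\ref{ThmMain}.
\end{proof}

\begin{remark}
The proof uses the time bound in only three ways. An update takes $O(n)$ steps, a query takes $O(\ell)$ steps, and storing a pattern takes $s^{O(1)}$ steps. So it does not help to read a whole update or query before responding.
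\end{remark}

\subsection{Total time with indivisible data}
In the \df{symbolic} bookmark problem, a $\mathsf{write}$ command delivers a new cell, called an \df{atom}, into a register. A $\mathsf{read}$ command must output from a register the atom last written at the position in question, if there is one. As in Pippenger's setting \cite{Pip97}, atoms can be moved and compared, but cannot be rebuilt from a code. The machine of Section~\ref{SecProblem} solves this version in real time too.

\begin{theorem}[Lower bound on total time]\label{ThmAtoms}
Suppose that a machine of bounded influence solves the symbolic bookmark problem. Then there is $\beta>0$ such that, for infinitely many $N$, it takes more than $\beta N\log N$ steps on some input of $N$ commands.
\end{theorem}
\begin{proof}
We use new parameters: $b=\ell=s$, $n=s^2$, $K=s^5$ and $r=\lfloor\log s/\log\Lambda\rfloor$. The input first stores $K$ uniform independent patterns, in $O(s^3)$ commands each. It continues with $Ks$ \emph{phases}. Each phase writes $n$ new atoms on the tape and then makes $s$ queries, for uniform independent indices. After padding, all these inputs have the same length $N=\Theta(Ks^3)$.

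Suppose that all of them take at most $\beta N\log N$ steps, where $\beta\le1$. The constants below do not depend on $\beta$. Choose a phase and one of its queries uniformly, and let $j$ be the index queried. In expectation, the query takes $O(\beta s\log s)$ steps and the phase takes $O(s^2\log s)$ steps. Since $\Lambda^r\le s$, the expected number of cells disturbed at radius $r$ during the phase is $O(s^3\log s)$.

Consider the heap just before the query. Let $E$ be the set of cells that have been created, or disturbed at radius $r$, since the phase began. Let $Y$ record the chosen phase and query, the $r$-balls of all cells of $E$ with their addresses and contents, and the tape positions of the $n$ current atoms. Addresses have $O(\log s)$ bits, so $\Ent(Y)=O(s^4\log^2s)=o(K)$. The index $j$ is independent of $Y$ and the patterns. Hence
\begin{equation}\label{EqAtoms}
\Ent(\pi_j\mid Y,j)\ge\ell\log b-\Ent(Y)/K=s\log s-o(1).
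\end{equation}

Let $Q$ be the set of cells of this heap held during the query. It contains the $\ell$ atoms selected by $\pi_j$. Cut its discovery forest at scale $r$. By Lemma~\ref{LemStable}, a cluster containing a current atom has its top in $E$. Describe each such cluster by the address of its top and $d+1$ bits for each of its cells. These bits say which pointers are edges of the cluster, and whether the cell is one of the atoms output. Together with $Y$, this description determines $\pi_j$. Its expected length is
\[
O\bigl(\Ex|Q|+(\Ex|Q|/r+\nu)\log s\bigr)=O(\beta s\log s)+O(\log s).
\]
For small $\beta$ and large $s$ this contradicts \eqref{EqAtoms}.
\end{proof}

The bound is optimal for this class. A machine that never overwrites can keep the tape and the tree of names in persistent binary tries indexed by cell numbers, and so handle $N$ commands in $O(N\log N)$ steps.

\section{Conclusion and future work}\label{SecConcl}
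Counting moves in a play, rewriting steps of a bounded-degree graph, or steps of a functional program gives a notion of real time strictly weaker than Sch\"onhage's. The reason is the same in each case: on average, a step of such a device is visible from only exponentially many cells in the distance. A game-semantic measure that is to agree with storage modification machines must therefore allow more than appending moves and following pointers.

We have not settled total time for bits. In our proof the query is much shorter than the update, so its extra cost could be absorbed by amortization.
\begin{quote}
Is there an online problem on words that a Sch\"onhage machine solves in linear total time, but no machine of bounded influence does?
\end{quote}
Moreover, the number $k$ of windows is exponential in $C$, so our argument forces the delay to grow only very slowly.
\begin{quote}
Does the bookmark problem require delay $\Omega(\log N)$ on machines of bounded influence?
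\end{quote}

\end{document}
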